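\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\eps{\varepsilon}\def\les{\lesssim}
\def\cL{\mathcal L}\def\cF{\mathcal F}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cH{\mathcal H}\def\cI{\mathcal I}\def\cJ{\mathcal J}
\def\saw{\operatorname{saw}}\def\re{\operatorname{Re}}\def\diag{\operatorname{diag}}
\def\jb#1{\langle #1\rangle}
\def\mat#1#2#3#4{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title{The Kuramoto-Sivashinsky equation has no absorbing ball of radius $O(L^{1/2})$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
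We prove that the largest energy per unit length on the global attractor of the
$L$-periodic Kuramoto-Sivashinsky equation tends to infinity with $L$. This disproves
the conjecture that the equation has an absorbing ball of radius $O(L^{1/2})$ in $L^2$.
We exhibit a cellular steady state on whose center-unstable manifold the \emph{backward}
flow is a dissipative system of two conservation laws on a lattice. The shocks of this
system destroy, one scale after another, a velocity field of arbitrarily large energy
density. Forward in time, this field emerges from a steady state.
\end{abstract}

\section{Introduction}
\subsection{The Kuramoto-Sivashinsky equation}
The equation
\begin{equation}\label{KS}\tag{K-S}
\partial_tu+u\partial_xu+\partial_x^2u+\partial_x^4u=0
\end{equation}
is a basic model of spatio-temporal chaos. It preserves the mean of periodic solutions
and commutes with the Galilean transformations $u\mapsto V+u(t,x-Vt)$. On $L$-periodic
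functions of mean zero it has a compact global attractor $\mathcal A_L$, the union of
the trajectories which exist and are bounded for all $t\in\R$. We are interested in
\[R(L)=\max_{u\in\mathcal A_L}\|u\|_{L^2(0,L)}.\]
This is the infimum of the radii of the absorbing balls, that is, of the balls around
$0$ which eventually contain the evolution of each bounded set.

In simulations the local statistics of $u$ do not depend on $L$ when $L$ is large
\cite{WH}. It has therefore long been conjectured that the energy is extensive (see
\cite{BrG,GF,IKX}), so that the optimal absorbing ball would satisfy
\begin{equation}\label{conj}
R(L)=O(L^{1/2}).
\end{equation}
Steady states obey this bound \cite{Mi}, and the cellular ones saturate it.

\subsection{Known bounds}
Nicolaenko, Scheurer and Temam \cite{NST} found an absorbing ball of radius $O(L^{5/2})$
for odd solutions. For general solutions, the exponents $5/2$, $8/5$ and $3/2$ were
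obtained in \cite{Go}, \cite{CEES} and \cite{BrG}, and Giacomelli and Otto \cite{GO}
proved the bound $o(L^{3/2})$. Otto \cite{Otto} then showed that the space-time averages
of $(|\partial_x|^\alpha u)^2$, $1/3<\alpha\le2$, grow at most like a power of $\ln L$.
Goldman, Josien and Otto \cite{GJO} simplified and sharpened this by means of a modified
K\'arm\'an-Howarth-Monin identity. The best available bound on $R(L)$ follows from the
estimate of Ingimarson, Kukavica and Xu \cite{IKX},
\begin{equation}\label{ikx}
\|u(t)\|_{L^2}\le CL^{5/6}+CL^{3/2}/t .
\end{equation}
To our knowledge, no lower bound better than $R(L)\ge cL^{1/2}$ was known.

\subsection{Main result}
We show that \eqref{conj} is false.
\begin{theorem}\label{intro}
There holds
\[\lim_{L\to\infty}\ \max_{u\in\mathcal A_L}\ \frac1L\int_0^Lu^2\,dx=+\infty .\]
\end{theorem}
Hence the exponent $5/6$ in \eqref{ikx} cannot be lowered to $1/2$, even if the second
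term is replaced by any function of $t$, $L$ and a bound on the data which vanishes as
$t\to\infty$.

The proof gives no useful rate of divergence. Moreover, the large energy is produced as
a transient. The theorem therefore does not concern time averages. Nor does it decide
whether $\limsup_{t\to\infty}\|u(t)\|_{L^2}\le CL^{1/2}$ holds for each solution
separately, which is how the conjecture is often written. It shows that this bound cannot
hold uniformly on bounded sets of data, as it would if it came from a Lyapunov
functional.

The mechanism comes from the viscoelastic description of cellular steady states by
Frisch, She and Thual \cite{FST}. Slow modulations of such a state behave like a
compressible gas, and their computations indicate that for long cells the viscosity of
this gas is negative. We turn this negative viscosity into a source of energy which
operates at arbitrarily many scales.

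Section \ref{s2} contains a stronger form of the theorem and the three propositions on
which it rests. We combine them in Section \ref{s3} and prove them in Sections \ref{s4},
\ref{s5} and \ref{s6}. The appendix collects facts on local maps and three weighted
inequalities.

\section*{General notations}
For a sequence we write $\nabla v_j=v_{j+1}-v_j$. If it is periodic, $\sum v$ is its sum
over a period and $\|v\|^2=\sum|v|^2$. We set $\jb x=1+|x|$ and
$\saw(x)=x-\lfloor x\rfloor-\frac12$, and $A\les B$ means $A\le CB$. A map $F$ between
spaces of bounded sequences is \emph{local} if it commutes with the shift, is of class
$C^{10}$, and the derivatives of $F_j$ decay faster than any power of the distance from
$j$ (see the appendix). The indices $a,b$ always satisfy $\{a,b\}=\{1,2\}$.

\section{Main theorem and structure of the proof}\label{s2}
\subsection{Main theorem}
\begin{theorem}\label{main}
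There is a constant $C$ with the following property. For every $M\ge1$ and every
sufficiently large $L$, \eqref{KS} has an $L$-periodic solution of mean zero, defined for
all $t\in\R$, which converges to a steady state as $t\to-\infty$, satisfies
$|\partial_xu|\le C$ for $t\le0$, and is such that
\[\big|\{x\in[0,L]:|u(0,x)|\le M\}\big|\le L/M .\]
\end{theorem}
Such a solution lies on the attractor. This gives Theorem \ref{intro} and, more generally:
\begin{corollary}
For every $p>0$, $\max_{u\in\mathcal A_L}\frac1L\int_0^L|u|^pdx\to\infty$ as $L\to\infty$.
\end{corollary}

\subsection{Structure of the proof}
The first ingredient is a steady state whose spectrum meets the imaginary axis only at
the origin, and does so from the unstable side. The state $u=0$ would not do, because of
its neutral modes $e^{\pm ix}$.

\begin{proposition}[A cellular state with negative viscosity]\label{P1}
There are $\ell_0>0$ and, for $\ell$ near $\ell_0$, an analytic family $\phi_\ell$ of odd
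$\ell$-periodic steady states with the following properties. Let $\phi=\phi_{\ell_0}$ and
$\cL v=-v''''-v''-(\phi v)'$.
\begin{enumerate}
\item[(i)] There is $\mu_0>0$ such that, for each $\theta\in[-\pi,\pi]$, $\cL$ has exactly
two eigenvalues with $\re\lambda>-\mu_0$ on the functions satisfying
$v(\cdot+\ell_0)=e^{i\theta}v$. Their real parts are positive for $\theta\ne0$, and
\[\lambda=\pm ic_0\theta+\nu\theta^2+O(\theta^3),\qquad c_0,\nu>0 .\]
\item[(ii)] The energy $e(\ell)=\frac1{2\ell}\int_0^\ell\phi_\ell^2$ satisfies
$(e'/\ell)'\ne0$ at $\ell_0$.
\end{enumerate}
\end{proposition}
Such spectra were studied numerically in \cite{FST,BJNRZ}; see also the recent preprint
\cite{pre} on rigorous Bloch stability and instability. Our proof is independent of these
works, and its arithmetic can be checked with a pocket calculator.

The second ingredient describes the center-unstable manifold of $\phi$ in the backward
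time $\tau=-t$. From now on a dot means $d/d\tau$. The unknowns $w_j=(\kappa_j,U_j)$,
$j\in\Z$, measure the elongation and the velocity of the $j$-th cell. Let
\[\mathbf e=(0,1),\qquad [w]=\sup_j\,(|\kappa_j|+|\nabla U_j|).\]
It is essential that only $[w]$ has to be small, and not $U$.

\begin{proposition}[Backward dynamics]\label{P2}
There are $\delta>0$ and a local map $\cF$ on $\ell^\infty(\Z;\R^2)$, with $\cF(0)=0$,
such that the equation
\begin{equation}\label{lat}
\dot w=\cF(w)
\end{equation}
has the following properties. Call a periodic solution, or its initial value,
\emph{admissible} if $\sup_{\tau\ge0}[w]<\delta$ and $w$ tends to a constant sequence as
$\tau\to\infty$.
\begin{enumerate}
\item[(i)] $\cF(w+V\mathbf e)=\cF(w)$ for $V\in\R$, and $e^{\tau\cF'(0)}$ grows
subexponentially on $\ell^\infty$ for $\tau\ge0$. On $N$-periodic sequences, $\sum\kappa$
is conserved, and the constants with $|\kappa|<\delta$ form a normally attracting
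manifold of equilibria.
\item[(ii)] An admissible $N$-periodic solution yields a solution $u$ of \eqref{KS} on
$t\le0$, with period $L=N\ell_0+\sum\kappa$ and $|\partial_xu|\le C$. At $t=0$ a period
consists of $N$ intervals of length at most $2\ell_0$, and $|u-U_j(0)|\le C$ on the
$j$-th of them. In the Galilean frame where its mean is zero, $u$ tends to a translate of
$\phi_{L/N}$ as $t\to-\infty$.
\item[(iii)] Near $w=0$ there is a local change of variables $w\mapsto q$ after which
\eqref{lat} reads
\begin{equation}\label{cons}
\dot q+\nabla F(q)=0,
\end{equation}
with $F$ local. The symbol $\Lambda$ of $\nabla F'(0)$ satisfies, with $c_1=-c_2=c_0$,
\begin{equation}\label{symb}
\Lambda+\Lambda^*\gtrsim\theta^2\ \text{ on }[-\pi,\pi],\qquad
\Lambda=i\theta\diag(c_1,c_2)+\nu\theta^2+O(\theta^3).
\end{equation}
Let $f$ be the restriction of $F$ to constants. Then $\partial_\tau q+\partial_xf(q)=0$
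is the system
\begin{equation}\label{whit}
\partial_\tau\ell+\partial_xV=0,\qquad
\partial_\tau(\ell V)+\partial_x\big(V^2/2-e(\ell)\big)=0,
\end{equation}
in the variables $q_a=k_0\big(\ell V/\ell_0+c_a(\ell-\ell_0)\big)$. Its speeds are
$\pm c(\ell)$, where $c^2=-e'/\ell$, and $k_0=c'(\ell_0)/(2c_0)\neq0$. The constant
$w=V\mathbf e$ corresponds to $(\ell_0,V)$.
\end{enumerate}
\end{proposition}

The third ingredient says that \eqref{lat} dissipates a sawtooth of \emph{fixed} amplitude
and \emph{arbitrarily large} period. This is a vanishing viscosity problem with shocks,
for a nonlocal system without a maximum principle.

\begin{proposition}[Dissipation of a sawtooth]\label{P3}
There is $A\ne0$ such that, for all large $N$, all $\vartheta\in[0,1]$ and all
$|\bar\kappa|\le\ell_0/N$, the datum
\begin{equation}\label{sawdata}
Z^0_j=\big(\bar\kappa,\ \vartheta A\saw(j/N)\big)
\end{equation}
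is admissible. If $Z$ is its solution and $T\ge0$, then every $N$-periodic sequence
within distance $N^{-2/3}$ of $Z(T)$ in $\ell^\infty$ is admissible too.
\end{proposition}

We will add up $n$ sawteeth with very different periods. Each of them disappears before
the next one has started to deform the cells. Thus $[w]$ stays small, although $U$ is
initially of size $\sqrt n$.

\section{Proof of Theorem \ref{main}}\label{s3}
\begin{lemma}[Superposition]\label{glue}
Let $W^0(\vartheta)$, $\vartheta\in[0,1]$, be a Lipschitz path of admissible data with a
common period, whose solutions tend to $0$, and with $W^0(0)=0$. Let $\chi:\R/\Z\to[0,1]$
be smooth and vanish near $0$. Then for all large $N$, and all $\vartheta,\bar\kappa$ as
in \eqref{sawdata}, the $N$-periodic datum
\begin{equation}\label{sum}
w_j^0=Z_j^0+W_j^0\big(\vartheta\chi(j/N)\big),\qquad0\le j<N,
\end{equation}
is admissible.
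\end{lemma}
\begin{proof}
Constants may depend on the path and on $\chi$. By compactness and normal attraction, the
solutions $W(\vartheta,\tau)$ satisfy $\sup_{\vartheta,\tau}[W]<\delta$ and
$|W|\les e^{-\mu\tau}$ for some $\mu>0$, and they are Lipschitz in $\vartheta$ uniformly
in $\tau$. Let $T=\mu^{-1}\ln N$.

Suppose that $\chi=0$ on $[-3r,3r]$. Let $\zeta$ be smooth, $1$-periodic and equal to
$\saw$ at distance more than $r$ from $\Z$. Let $\tilde w$ be the solution whose datum is
\eqref{sum} with $\zeta$ in place of $\saw$, and set
\[\hat w_j(\tau)=\vartheta A\zeta(j/N)\mathbf e+W_j\big(\vartheta\chi(j/N),\tau\big).\]
For fixed $j$, $\hat w_i$ differs from an exact solution by $O(|i-j|/N)$. By locality,
$\hat w$ solves \eqref{lat} up to $O(1/N)$. Locality and Galilean invariance also give
$\|\cF'(w)-\cF'(0)\|\les[w]$. Therefore $y=\tilde w-\hat w$ satisfies, in $\ell^\infty$,
\[|\dot y-\cF'(0)y|\les(e^{-\mu\tau}+N^{-1}+|y|)|y|+N^{-1},\qquad|y(0)|\les N^{-1}.\]
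In an equivalent norm, $\|e^{\tau\cF'(0)}\|\le e^{\mu\tau/8}$. Gronwall's lemma yields
$|y|\les N^{-1}e^{\mu\tau/4}\le N^{-3/4}$ on $[0,T]$. The same applies with $\chi=0$.

Two solutions whose data are bounded and agree for $|i-j|\le rN$ differ at $j$ by at most
$C_pN^{-p}e^{C_0\tau}$ for every $p$, by \eqref{prop}. On $[0,T]$ this is $O(1/N)$.
Hence, up to $O(1/N)$, we have $w_j=Z_j$ if $j/N$ is within $2r$ of $\Z$, and
$w_j=\tilde w_j$ otherwise. In the latter region we also get
$Z_j=\vartheta A\zeta(j/N)\mathbf e+O(N^{-3/4})$. The proof of Proposition \ref{P3} gives
$[Z]\le\delta/2$. We conclude that $[w]<\delta$ on $[0,T]$ and that
$|w(T)-Z(T)|\les N^{-3/4}$. Proposition \ref{P3} now applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $\bar\kappa=0$, \eqref{sum} is again a Lipschitz path of admissible data starting at
$0$. If $W^0$ has $\kappa\equiv0$, then so has $w^0$, and its solution tends to
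$V(\vartheta)\mathbf e$, where $V$ is Lipschitz by normal attraction. After subtracting
$V(\vartheta)\mathbf e$ we may apply Lemma \ref{glue} again. Starting from $W^0=0$, we
apply it $n$ times. The last time we take $N=\lfloor L/\ell_0\rfloor$ and
$\bar\kappa=L/N-\ell_0$, which is allowed for all large $L$.

Consider, for $\vartheta=1$, the empirical law of $U_j$ over a period. At each step, as
$N\to\infty$ and then $|\{\chi\ne1\}|\to0$, the law of \eqref{sum} converges weakly to
the previous law convolved with the uniform law on an interval of length $|A|$. Up to a
translation, the final law can thus be made as close as we wish to the $n$-fold
convolution of this uniform law, whose density is $O(n^{-1/2})$. In particular we can
ensure that
\[\sup_{V\in\R}\ \#\{0\le j<N:|U_j-V|\le M+C\}\les NMn^{-1/2}.\]
We choose $n\gg M^4$, apply Proposition \ref{P2}(ii), and continue $u$ to $t>0$.
\end{proof}

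\section{Proof of Proposition \ref{P1}}\label{s4}
In this section we rescale the period to $2\pi$. The equation becomes
$u_t+uu_x+\gamma u_{xx}+u_{xxxx}=0$ with $\gamma=(\ell/2\pi)^2$. Let
$d_m=m(m^2-\gamma)$.

\medskip\noindent{\it Step 1. The branch.}
The function $\phi=-2\sum_{m\ge1}\beta_m\sin mx$ is steady if
\begin{equation}\label{steady}
d_m\beta_m=\frac12\sum_{0<j<m}\beta_j\beta_{m-j}-\sum_{j\ge1}\beta_j\beta_{j+m},
\qquad m\ge1 .
\end{equation}
Take as unknowns $x_1=\beta_1^2$, $x_m=\beta_m$ for even $m$, and $x_m=\beta_m/\beta_1$
for odd $m\ge3$. Write the first two equations as
\[x_2=\gamma-1-\beta_1^{-1}\sum_{j\ge2}\beta_j\beta_{j+1},\qquad
x_1=4(4-\gamma)\beta_2+2\sum_{j\ge1}\beta_j\beta_{j+2},\]
and divide the others by $d_m$ or $d_m\beta_1$. This is a fixed point problem for a
polynomial map of $x$. Consider the polydisc corresponding to
\[|\beta_1|<5.5,\qquad|\beta_2|<1.7,\qquad|\beta_m|<0.55\cdot5^{3-m}\quad(m\ge3),\]
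the radius for odd $m\ge3$ being divided by $5.5$. For $1\le\gamma\le5/2$, the triangle
inequality shows that the map multiplies the radii of $x_1,\dots,x_4$ by at most $0.89$,
$0.99$, $0.94$, $0.78$, and the other radii by at most $(72+35(m-5))/d_m<0.65$. A
holomorphic map sending a bounded domain of a Banach space strictly into itself has a
unique fixed point, which is the limit of the iterates \cite{EH}. We obtain a real fixed
point, analytic in $\gamma$ near $[1,5/2]$.

At $\gamma=1$ it is $0$, and $x_1=12(\gamma-1)+O((\gamma-1)^2)$. The analytic function
$e=\gamma^{-3}\sum\beta_m^2$ therefore has value $0$ and slope $12$ at $\gamma=1$, whereas
$|e|<3$ at $\gamma=5/2$. So it is not affine in $\gamma$, and (ii) holds for all
$\gamma\ne5/2$ close to $5/2$. It remains to prove (i) at $\gamma=5/2$, since the
inequalities below persist under a small change of $\gamma$.

Let $\gamma=5/2$. Substituting the endpoints, one checks that the map preserves the
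compact box
\begin{gather*}
x_1\in[9.865,9.875],\quad x_2\in[1.3994,1.3999],\quad x_3\in[0.07009,0.07015],\\
x_4\in[0.0306,0.0309],\quad x_5\in[0.0011,0.0012],\quad
|x_m|\le0.0005\cdot8^{6-m}\ \ (m\ge6),
\end{gather*}
the last bound being divided by $3.15$ for odd $m$. (For $m\ge6$ the bound is multiplied
by at most $(116+66(m-5))/d_m<1$.) By Schauder's theorem the fixed point lies in this box.
Hence $\sum m|\beta_m|\le6.8$ and
\begin{equation}\label{beta}
\sum|\beta_m-\beta_m^*|\le0.004,\qquad\beta^*=(3.142,\ 1.4,\ 0.22,\ 0.031,\ 0.004,\ 0,\dots).
\end{equation}

\noindent{\it Step 2. Reduction to $\theta=0$ and $\theta=\pi$.}
The monodromy matrix $\mathcal M(\lambda)$ of $\cL v=\lambda v$ has determinant one and,
as $\phi$ is odd, is conjugate to its inverse. So
$\Delta_\theta=\frac1{16}e^{-2i\theta}\det(\mathcal M-e^{i\theta})$, whose zeros are the
eigenvalues, is a monic quadratic polynomial in $t=\sin^2(\theta/2)$:
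\begin{equation}\label{hill}
\Delta_\theta=(1-t)\Delta_0+t\Delta_\pi-t(1-t).
\end{equation}
For $\theta=0,\pi$ the Fourier coefficients split into the sectors $v_{-m}=\pm v_m$, where
$m=1,2,\dots$ or $m=\frac12,\frac32,\dots$. With $\beta_{-j}=-\beta_j$, $\cL$ acts in the
sector $(\theta,\pm)$ as
\[M=K(G-d),\qquad K=\diag(m),\quad d=\diag(d_m),\quad G_{mn}=\beta_{m-n}\pm\beta_{m+n}.\]
For $\theta=0$ the mean adds one eigenvalue $0$. The function $\Delta_\pi$ is the product
over its two sectors of the Fredholm determinants $\det(K^{-4}(\lambda-M))$. Indeed, both
are entire of order less than one and have the same zeros. As $\lambda\to+\infty$, both
are asymptotic to their common value for $\phi=0$, namely $\cos^2\pi k_+\cos^2\pi k_-$
with $k_\pm^4-\gamma k_\pm^2+\lambda=0$. Likewise $\Delta_0$ is $\pi^4\lambda$ times the
product for its two sectors.

\medskip\noindent{\it Step 3. The four sectors.}
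Separate the first two modes, $M=\mat {M_0}BCD$. For a matrix $P$ with two columns let
\[S(P)=M_0+BP,\qquad\mathcal R(P)=K^{-1}\big(PS(P)-C-DP\big).\]
If $\mathcal R(P)=0$, then $M$ is similar to $\mat{S(P)}B0{D-PB}$. The table lists the
nonzero rows of an approximate solution $P^*$.
\[\renewcommand{\arraystretch}{1.5}
\begin{array}{c|cccc|c}
\text{sector}&\multicolumn{4}{c|}{10^4P^*}&S^*\\\hline
(\pi,+)&(726,3275)&(98,708)&(19,112)&(2,16)&\mat{2.09}{-1.07}{6.45}{-0.79}\\
(\pi,-)&(947,3382)&(129,721)&(24,115)&(3,16)&\mat{-1.09}{-2.55}{2.13}{-1.53}\\
(0,-)&(522,1802)&(60,375)&(10,53)&(1,7)&\mat{0.02}{-3.63}{5.50}{-7.30}\\
(0,+)&(503,1797)&(58,374)&(10,53)&(1,7)&\mat{2.83}{-3.18}{6.39}{-7.17}
\end{array}\]
Let $|\cdot|$ be the Hilbert-Schmidt norm. With $\beta^*$ in place of $\beta$,
multiplying out gives $|d^{-1/2}\mathcal R(P^*)|\le0.005$ and $|S(P^*)-S^*|\le0.01$.
By \eqref{beta}, returning to $\beta$ changes $G$ by at most $0.008$ in operator norm, and
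these bounds become $0.01$ and $0.034$.

Let $P=P^*+Y$ with $|d^{1/2}Y|\le0.02$. The triple $(|B|,|P|,|S(P)|)$ is at most
$(5.4,0.37,7)$ for $\theta=\pi$ and $(7.1,0.2,10.6)$ for $\theta=0$, and $|BY|\le0.036$.
On the high modes $d_m\ge9.375$, and $G$ is skew up to an operator of norm $0.005$. Hence
\[\langle\mathcal R(P)-\mathcal R(P^*),Y\rangle\ge|d^{1/2}Y|^2-4.1|Y|^2
\ge\tfrac12|d^{1/2}Y|^2 .\]
So $\langle\mathcal R(P),Y\rangle\ge0$ when $|d^{1/2}Y|=0.02$. Brouwer's theorem, applied
to Galerkin truncations, gives a zero $P$ of $\mathcal R$, and $|S(P)-S^*|\le0.07$. In the
order of the table, the characteristic polynomials of $S(P)$ are thus
\begin{equation}\label{polys}
\begin{aligned}
p_+&=\lambda^2-T_+\lambda+D_+,&T_+&\in[1.2,1.4],&D_+&\in[4.7,5.8],\\
p_-&=\lambda^2+T_-\lambda+D_-,&T_-&\in[2.5,2.8],&D_-&\in[6.8,7.4],\\
p_0&=\lambda^2+T_0\lambda+D_0,&T_0&\in[7.1,7.4],&D_0&\in[19,20.6],\\
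p_1&=\lambda(\lambda+T_1),&T_1&\in[4.2,4.5].
\end{aligned}
\end{equation}
For $p_1$ we used $\cL\phi'=0$ and the following bound on the high block.

For $\re\lambda\ge0$, the operator $Q=K^{-1}(\lambda-D+PB)$ has Hermitian part at least
$d-1$. Thus $D-PB$ is strictly stable, $|\det K^{-3}Q|\ge\prod(d_m-1)/m^3$, and the
Hermitian part of $Q^{-1}$ lies between $0$ and $(d-1)^{-1}$. For $\lambda=i\omega$, the
last fact gives
\[0\le\partial_\omega\arg\det(K^{-3}Q)\le\sum\frac1{m(d_m-1)}.\]
The sum is less than $0.065$ for $\theta=\pi$ and $0.0275$ for $\theta=0$. For
$\theta=\pi$ the product equals $\cos(\pi\sqrt{5/2})\prod(1-1/d_m)>0.208$. Consequently,
for $\lambda=i\omega$ and $\omega\ge0$,
\begin{equation}\label{fact}
\begin{aligned}
\Delta_\pi&=(256/81)^2p_+p_-H_\pi,&0&\le\arg H_\pi\le0.13\,\omega,\quad|H_\pi|\ge0.043,\\
\Delta_0/\lambda^2&=(\lambda+T_1)p_0H_0,&0&\le\arg H_0\le0.055\,\omega .
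\end{aligned}
\end{equation}
All arguments are continuous in $\omega$ and vanish at $\omega=0$. Since
$|p_\pm(i\omega)|^2\ge T_\pm^2(D_\pm-T_\pm^2/4)$, we have $|p_+p_-|\ge14.2$ and
$|\Delta_\pi(i\omega)|>6$.

\medskip\noindent{\it Step 4. No eigenvalue crosses the imaginary axis.}
Let $0<t<1$. By \eqref{hill}, $\Delta_\theta(0)>0$. Suppose that $\cL v=i\omega v$ with
$\omega>0$ and $\|v\|_{L^2}=1$. Testing with $v$ gives
$\|v'\|^4-2.5\|v'\|^2\le\frac12\max|\phi'|\le6.8$ and $\omega\le\max|\phi|\,\|v'\|<20$.
Let $\varphi_\pi=\arg\Delta_\pi$ and $\varphi_0=\arg(\Delta_0/\lambda^2)$. By
\eqref{hill}, $\arg(\Delta_\pi-1+t)\equiv\varphi_0$ modulo $2\pi$. This argument differs
from $\varphi_\pi$ by at most $\frac15\min(1,|\varphi_\pi|)$. We reach a contradiction by
showing that
\begin{equation}\label{phase}
\tfrac15\min(1,|\varphi_\pi|)<\varphi_0-\varphi_\pi<2\pi-\tfrac15
\qquad\text{for }0<\omega\le20 .
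\end{equation}
With $y=\omega^2$,
\[p_+p_-=(D_+-y)(D_--y)+T_+T_-y+i\omega\big(T_-(D_+-y)-T_+(D_--y)\big).\]
The real part is at least $y^2-8.5y+31.96$ for $y\le4.7$, and at least $12$ afterwards.
The last bracket is decreasing in $y$, and at most $8.08-1.6y$ for $y\le5.8$. Hence
$-\pi/2<\arg(p_+p_-)\le0.29\,\omega$, and $\arg(p_+p_-)\le0$ for $\omega\ge2.25$. For
$\omega\ge7$ we have $\arg(p_+p_-)\ge\arg p_--\pi\ge-0.5$. Next, $\arg p_0$ and
$\arg(\lambda+T_1)$ are increasing. On $[0,2.25]$ they are at least $0.34\,\omega$ and
$0.2\,\omega$, by $\tan z\le z/(1-4z^2/\pi^2)$ and by concavity, respectively. Evaluating
them at $\omega=7$ and $\omega=20$, we obtain from \eqref{polys} and \eqref{fact}
\[\begin{array}{c|c|c}
\omega&\varphi_\pi&\varphi_0\\\hline
(0,2.25]&[-\pi/2,\ 0.42\,\omega]&[0.54\,\omega,\ 3.6]\\
{[2.25,7]}&[-\pi/2,\ 0.91]&[1.2,\ 3.6]\\
{[7,20]}&[-0.5,\ 2.6]&[3,\ 5.3]
\end{array}\]
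and \eqref{phase} follows.

The number of unstable eigenvalues is therefore the same for all $\theta\neq0$, and it is
two at $\theta=\pi$. At $\theta=0$ the eigenvalue $0$ is double and the others are
strictly stable. Compactness gives $\mu_0$. Finally,
$\Delta_0=C_0\lambda^2(1+b_0\lambda+\dots)$ and
$\Delta_\pi-1=C_\pi(1+b_\pi\lambda+\dots)$, with $C_0,C_\pi>0$ and
$b_\pi\le\frac65\cdot0.42<0.54\le b_0$. Inserting this in \eqref{hill} gives the expansion
in (i), with $c_0^2=C_\pi/(4C_0)$ and $\nu=c_0^2(b_0-b_\pi)/2$ in the present units. \qed

\section{Proof of Proposition \ref{P2}}\label{s5}
{\it Step 1. Modulated variables.}
As in \cite{BJNRZ}, we look for $u$ in the form $u(t,y+\psi(t,y))=\phi(y)+v(t,y)$. With
$D=(1+\psi_y)^{-1}\partial_y$, \eqref{KS} becomes
\[v_t+(\phi+v-\psi_t)D(\phi+v)+(D^2+D^4)(\phi+v)=0 .\]
For $z=v-\phi'\psi$ this reads $z_t-\cL z=n$. Here $n$ is a smooth function of $y$,
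$v-\psi_t$, $\partial_y^kv$ and $\partial_y^k\psi$ ($1\le k\le4$), which is periodic in $y$
and vanishes to second order in the other arguments.

Take $\chi_0\in C_c^\infty$ with $\sum_j\chi_0(\cdot-j\ell_0)=1$ and let
$\Psi z=-\chi_0*(\phi'z)/\int_0^{\ell_0}\phi'^2$. Then $\Psi\phi'=-1$ and $\Psi1=0$. We
take $z$ as the unknown and define $\psi=\Psi z$, $v=z+\phi'\psi$. The linear operator
\[\cJ z=\big(v-\Psi\cL z,\ \partial_y^kv,\ \partial_y^k\psi\big)_{1\le k\le4}\]
annihilates $\phi'$ and $1$, because $\cL\phi'=0$ and $\cL1=-\phi'$. Since
$\psi_t=\Psi\cL z+\Psi n$, the implicit function theorem gives $n=\mathcal N(\cJ z)$, where
$\mathcal N$ is a local map near $0$ in $C^{1/2}_b(\R)$ which vanishes to second order.

\medskip\noindent{\it Step 2. Splitting.}
Choose a smooth $2\pi$-periodic basis $B_1(\theta),B_2(\theta)$ of the spectral subspace
of Proposition \ref{P1}(i), with $B_a(-\theta)=\overline{B_a(\theta)}$, $B_1(0)=-\phi'$ and
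$B_2(0)=1$. This is possible because $GL_2(\mathbb C)$ is connected. Then
$B_a=\sum_je^{ij\theta}E_a(\cdot-j\ell_0)$ for real Schwartz functions $E_a$, and similarly
for the dual basis. We decompose
\[z=\sum_j(X_jE_1+U_jE_2)(\cdot-j\ell_0)+z^s,\qquad z^s=\Pi^sz,\]
where $\Pi^s$ is the projection on the spectrum in $\{\re\lambda\le-\mu_0\}$, and we set
$\kappa=\nabla X$. As $\cJ\phi'=\cJ1=0$, summation by parts gives
$\cJ z=\cJ^c(\kappa,\nabla U)+\cJ z^s$ with $\cJ^c$ local and linear.

The matrix $(m_{ik}(\theta))$ of $\cL$ in our basis equals $\mat0100$ at $\theta=0$ and has
determinant $O(\theta^2)$. So $m_{21}=O(\theta^2)$. Therefore $w=(\kappa,U)$ solves
$w_t=\mathsf Mw+\mathsf Pn$, where $\mathsf P$ is local and $\mathsf M$ has the smooth
symbol
\[\begin{pmatrix}m_{11}&(e^{i\theta}-1)m_{12}\\m_{21}/(e^{i\theta}-1)&m_{22}\end{pmatrix}
=O(\theta).\]
By Wiener's lemma the spectrum of $\mathsf M$ on $\ell^\infty$ lies in
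$\{\re\lambda\ge0\}$, so $e^{-\tau\mathsf M}$ grows subexponentially.

\medskip\noindent{\it Step 3. The center-unstable manifold.}
We use the Lyapunov-Perron method (see \cite{VI}). Let $\Gamma$ be a smooth truncation of
real numbers, equal to the identity on $[-\delta_1,\delta_1]$, with
$|\Gamma|\le2\delta_1$ and $|\Gamma'|\le1$. It acts on sequences entrywise. Given
$w^0\in\ell^\infty$, we solve on $t\le0$
\begin{gather*}
w(t)=e^{t\mathsf M}w^0+\int_0^te^{(t-t')\mathsf M}\mathsf Pn\,dt',\qquad
z^s(t)=\int_{-\infty}^te^{(t-t')\cL}\Pi^sn\,dt',\\
n=\mathcal N\big(\cJ^c\Gamma(\kappa,\nabla U)+\cJ z^s\big).
\end{gather*}
The spectral gap and the parabolic Schauder estimate in the space variable
\cite[Section 4.3]{Lu} give
\[\|z^s(t)\|_{C^{4+1/2}}\les\sup_{t'\le t}e^{-\mu_0(t-t')/2}\|n(t')\|_{C^{1/2}}.\]
For small $\delta_1$, the resulting map of $n$ preserves the set
$\{\sup_t\|n\|_{C^{1/2}}\le\delta_1\}$. There it has Lipschitz constant $O(\delta_1)$ for
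each of the norms $\sup_te^{\mu t}\|n\|_{C^{1/2}}$, $\mu_0/40\le\mu\le\mu_0/2$. By the
appendix, this remains true with spatial weights. Hence there is a unique fixed point.
Its derivative of order $k\le11$ with respect to $w^0$ solves a linear equation with the
same contraction, forced by products of lower derivatives. By induction it is bounded in
the norm with $\mu=k\mu_0/40$, also with a spatial weight on one argument. The Taylor
remainders are estimated in the same way. So $w^0\mapsto(n(0),z^s(0))$ is local.

A time shift of the fixed point is the fixed point for the datum $w(t)$. Thus $w$ solves
\eqref{lat} with $\cF(w^0)=-\mathsf Mw^0-\mathsf Pn(0)$. Adding $V\mathbf e$ to $w^0$ does
not change $n$, and the first component of $\cF$ is a difference. This proves (i), except
for the statement on constants.

If $[w]\le\delta_1$ at all times, the truncation is inactive. We recover $X$ from its
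equation, then $z,\psi,v$, and we obtain a classical solution $u$. If $w$ is $N$-periodic,
then $v$ is $N\ell_0$-periodic and $\psi(\cdot+N\ell_0)=\psi+\sum\kappa$. Moreover $v_y$,
$\psi_y$ and, on $[j\ell_0,(j+1)\ell_0]$, $v-U_j$ are $O(\delta_1)$. This proves (ii),
except for the convergence.

\medskip\noindent{\it Step 4. Conservation form.}
Let $x_j=j\ell_0+\psi(t,j\ell_0)$ and
$\mathcal C_j=(x_{j+1}-x_j-\ell_0,\int_{x_j}^{x_{j+1}}u)$. With $V_j=dx_j/dt$,
\[\dot{\mathcal C}+\nabla\mathcal G=0,\qquad
\mathcal G_j=\big(V_j,\ (V_ju-u^2/2-u_x-u_{xxx})(x_j)\big).\]
Near $w=0$, $\mathcal C$ and $\mathcal G$ are local functions of $w$. Write
$\mathcal C'(0)=C_0+\nabla\mathsf K$, with $\mathsf K$ local and linear. The matrix $C_0$
is triangular with diagonal $(1,\ell_0)$. So
$\tilde q=\mathcal C(w)-\nabla\mathsf Kw=C_0w+O(w^2)$ is a local change of variables, and
$\tilde q$ is conserved with flux $\mathcal G+\mathsf K\cF$.

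In particular small constants are equilibria. They correspond to periodic travelling waves
near $\phi$. On periodic functions $\cL$ has kernel $\R\phi'$ and maps onto the functions
of mean zero. By the implicit function theorem, these waves are translates of
$V+\phi_\ell(x-Vt)$. Since $\phi_\ell^2/2+\phi_\ell'+\phi_\ell'''=e(\ell)$, on them
$\tilde q=(\ell-\ell_0,\ell V)$ and the flux is $(V,V^2/2-e)$. This is \eqref{whit}.
Comparing speeds gives $c(\ell_0)=c_0$, and $k_0\ne0$ by Proposition \ref{P1}(ii).

Divided by $i\theta$, the symbol of the linearized equation for $\tilde q$ has simple real
eigenvalues at $\theta=0$. Near $0$ it is thus diagonalized by a smooth matrix
$\mathsf T(\theta)$, and we take for $\mathsf T(0)$ the linear change of variables in
(iii). For $\theta\ne0$ the symbol has a strict Lyapunov form. These forms make up a
convex set, so a partition of unity glues them to $\mathsf T^*\mathsf T$. Taking a square
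root and extending the unitary factor, we extend $\mathsf T$ to a smooth periodic
invertible symbol with $\mathsf T(-\theta)=\overline{\mathsf T(\theta)}$. Then
$q=\mathsf T\tilde q$ satisfies (iii).

At nearby constants the speeds remain real and simple, so the eigenvalues of the symbol
still have real part $\gtrsim\theta^2$. For $\delta\ll\delta_1$ this gives the normal
attraction in (i). Admissible solutions therefore converge exponentially, and so does the
position of the cells in the limiting frame. This completes (ii). \qed

\section{Proof of Proposition \ref{P3}}\label{s6}
We work with \eqref{cons}. We take $A$ small with $k_0A>0$ and let $\eps_0=\vartheta k_0A$.
We will construct an approximate solution, and show that the exact one stays close to it
in $\ell^2$ of a whole period, hence uniformly. The approximate solution has its own time
$s$, and we write
\[\eps=N/s,\qquad N/\eps_0\le s\le N^{5/3}.\]
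Until Step 4 below we assume that $\eps_0>N^{-2/3}$. The symbol $o(1)$ denotes quantities
which are uniformly small when $A$ is small and $N$ is large.

The Riemann invariants $r_{1,2}=k_0(V\pm\int_{\ell_0}^\ell c)$ of \eqref{whit} agree with
$q_{1,2}$ to first order. The speeds are $\lambda_{1,2}=\pm c$, where $c$ is a function of
$r_1-r_2$ with derivative $1$ at $0$. Hence, for some constants $\gamma_a$,
\begin{equation}\label{fpp}
f_a''(0)(v,v)=v_a^2-2v_1v_2+\gamma_av_b^2 .
\end{equation}
The functions $V$ and $V^2/2+\iint c^2$ are entropies. Their quadratic parts are nonzero
multiples of $q_1^2-q_2^2$ and $q_1^2+q_2^2$. So there are entropies
$\eta_a=q_a^2/2+O(|q|^3)$.

The \emph{strength} $\eps_a$ of a Lax $a$-shock $(q_-,q_+)$ is the drop of $r_a$ across it.
Recall that $r_b$ then jumps by $\eps_a^3$ times a smooth function of $(q_-,\eps_a)$, and
that the speed is $\sigma=\frac12(\lambda_a(q_-)+\lambda_a(q_+))+O(\eps_a^2)$.

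\begin{lemma}[Inviscid sawtooth]\label{inv}
The system $\partial_sq+\partial_xf(q)=0$ has a piecewise $C^1$ solution $q^I$ on
$s\ge N/\eps_0$, with initial value $\eps_0\saw(x/N)(1,1)$, and with one Lax shock
$X_a(s)$ of each family per period. It satisfies
\[|q^I|\les\eps,\qquad\partial_xq_a^I=(1+o(1))/s\ \text{ off the shocks},\qquad
\eps_a=(1+o(1))\eps .\]
Between crossings of the shocks, $|dq_\pm/ds|\les1/s$ and $|d\eps_a/ds|\les\eps/s$. At a
crossing, $\eps_a$ changes by $O(\eps^3)$.
\end{lemma}
\begin{proof}
By scaling let $N=1$. We use the local theory of Li and Yu \cite{LY}: piecewise $C^1$ data
whose jumps are resolved by weak Lax shocks have a piecewise $C^1$ solution with these
shocks, which persists until two shocks meet, as long as the $C^1$ norms stay bounded and
the strengths stay small and positive. The initial jump is resolved by two shocks. So is
the jump formed at a crossing, with strengths changed by $O(\eps^3)$. It thus suffices to
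improve the a priori bounds $\frac12\le s\,\partial_xr_a\le2$ and $|q^I|\ll1$.

By periodicity these bounds give $\eps_a=\int\partial_xr_a+O(\eps_b^3)\sim1/s$. Since $q^I$
has mean zero, $|q^I|\les1/s$. Following Lax \cite{Lax}, we note that
$Y=\sqrt{c/c_0}\,\partial_xr_1$ satisfies $d(1/Y)/ds=1+O(1/s)$ along $1$-characteristics.
Traced backward, these never meet the $1$-shock, and they cross the $2$-shock $O(1)$ times
per unit time. Differentiating the jump of $r_1$ along the $2$-shock, we see that
$(c-\sigma)\partial_xr_1$ jumps by $O(s^{-3})$. If $\bar c$ is the mean of the two values
$c_\pm$, then $c_\pm-\sigma=2\sqrt{c_\pm\bar c}+O(s^{-2})$. So $Y$ jumps by $O(s^{-3})$,
and $1/Y$ by $O(1/s)$. Altogether
$1/Y=s+O(\eps_0+\ln(\eps_0s))=s(1+O(\eps_0))$. The same argument applies to $r_2$. Finally,
on each side of the $a$-shock, $dr_a/ds=(\sigma-\lambda_a)\partial_xr_a=O(\eps/s)$.
\end{proof}

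For a function $\Omega$ on $\R$, let $\mathsf A\Omega(x)=\int_x^{x+1}\Omega$, so that
$\partial_x\mathsf A=\nabla$, and let $F[\Omega](x)=F_0((\mathsf A\Omega(x+j))_j)$. Let
\[\rho^\eps(x)=\frac{\eps^2}{8\nu}\cosh^{-2}\frac{\eps x}{4\nu},\qquad\int\rho^\eps=\eps .\]
We need exact shock profiles. For schemes of finite range they were constructed in
\cite{BG}. We use a long-wave multiplier argument in the manner of \cite{FP}.

\begin{lemma}[Shock profiles]\label{prof}
For a Lax $a$-shock near $0$ with strength $\eps$ and speed $\sigma$, there is $\Omega$
with $\Omega(\pm\infty)=q_\pm$ and $F[\Omega]-f(q_\pm)=\sigma(\Omega-q_\pm)$. Let
$P=\Omega-q_\pm$ for $\pm x>0$, and let $e_a$ be the $a$-th basis vector. Then, as
$(q_-,\eps)\to0$,
\[\Omega'=-\rho^\eps e_a+o(1)\eps^2\jb{\eps x}^{-6},\qquad
|P|+|\partial_{q_-}P|+\eps|\partial_\eps P|\les\eps\jb{\eps x}^{-5}.\]
\end{lemma}
\begin{proof}
Set $\Omega=q_-+\eps Y(\eps x)$. The equation becomes $Y+\mathsf G\,Q(Y)=0$. Here
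$\eps^2Q$ is the nonlinear part of $F[\cdot]$ at $q_-$, and $\mathsf G$ has the symbol
$\eps\,m(\eps\xi)^{-1}$, where $m(\theta)=\Lambda_{q_-}(\theta)/(i\theta)-\sigma$ and
$\Lambda_{q_-}$ is the symbol of $\nabla F'(q_-)$. By \eqref{symb} and $\sigma\ne0$,
$m^{-1}$ is bounded on $\R$ away from $\theta=0$. Near $\theta=0$ one eigenvalue of $m$ is
of order one and the other is $(\frac12+o(1))\eps-i\theta(\nu+O(|\theta|+|q_-|))$. Hence
the symbol of $\mathsf G$ converges, uniformly together with six derivatives, to
$(\frac12-i\nu\xi)^{-1}e_a\otimes e_a$.

We work in the algebra $\{Y:Y(-\infty)=0,\ \jb x^6Y'\in H^1\}$. By locality, $Q$ is
bounded in $C^2$ on bounded sets. It converges to $\frac12f''(0)(Y,Y)$ in $C^1$ with the
loss of one derivative, which the limiting multiplier regains. So the equation converges
in $C^1$ to
\[Y_b=0,\qquad\nu Y_a'=\tfrac12Y_a(1+Y_a).\]
This is solved by $Y_a=-\frac12(1+\tanh(x/4\nu))$. The linearization
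$\nu\partial_x+\frac12\tanh(x/4\nu)$ is onto, with kernel $\R Y_a'$. With the normalization
$Y_a(0)=-\frac12$, the implicit function theorem gives $Y$. Its limit at $+\infty$
satisfies the Rankine-Hugoniot condition with speed $\sigma$, so $\Omega(+\infty)=q_+$.
Finally, $\partial_{q_-}$ and $\eps\partial_\eps$ of the equation are bounded. Indeed, the
rescaled averages $Y\mapsto\int_j^{j+1}Y(\cdot+\eps y)dy$ have $\eps\partial_\eps$
polynomially bounded in $j$, as an integration by parts shows. The bounds on $P$ follow.
\end{proof}

Let $\rho_a$ be the $N$-periodization of $\rho^\eps(\cdot-X_a)$, let $d_a$ be the distance
to $X_a+N\Z$, and set
\[p_a=\frac1s-\rho_a,\qquad g=\frac1s+\sum_a\eps^2\jb{\eps d_a}^{-4}.\]
Note that $g\les\eps^2$, $\sum g\les\eps$ and $g(x)\les\jb{x-y}^4g(y)$.

\begin{lemma}[Approximate solution]\label{app}
There is an $N$-periodic function $\bar q(x,s)$, Lipschitz except for jumps in $s$ at the
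crossing times, such that $|\bar q|\les\eps$, $|\sum_j\bar q(x+j,s)|\les1$ and
\begin{gather}
\partial_x\bar q_a=p_a+o(1)g,\qquad\partial_s\bar q_a=-c_ap_a+o(1)g,\label{A1}\\
\partial_s\bar q+\nabla F(\bar q)=\nabla R_1+R_2,\qquad
\Big(\int\|R_1\|^2ds\Big)^{1/2}+\int\|R_2\|ds+\sum\|\mathrm{jumps}\|\les\eps_0^{1/2}.
\label{A2}
\end{gather}
The norms are suprema over the lattices $x+\Z$. Initially
$\|\bar q-q^I\|\les\eps_0^{1/2}$.
\end{lemma}
\begin{proof}
Let $\omega=q^I+\sum P(\cdot-X)$, the sum being over all shocks $X\in X_a+N\Z$ with their
current parameters. The jumps in $x$ cancel. Let $\bar q=\mathsf A\omega$. Let $R_2$ be the
part of $\partial_s\bar q$ which comes from the variation of the parameters of the
profiles. By Lemmas \ref{inv} and \ref{prof}, $|R_2|\les\frac\eps s\sum_a\jb{\eps d_a}^{-5}$,
so $\|R_2\|\les\eps^{1/2}/s$. Likewise the jump at a crossing has norm $O(\eps^{3/2})$.
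These lemmas also give \eqref{A1} and the bounds on $\bar q$.

Write $H=\Omega-P$ for the step function of a shock. Since $\sigma P=F[\Omega]-f(H)$, the
equation in \eqref{A2} holds with
\[R_1=F[\omega]-f(q^I)-\sum\big(F[\Omega]-f(H)\big).\]
Fix $x$, and let $D$ be the distance from $X_1$ to $X_2+N\Z$. We have
\begin{gather*}
\omega(y)=q^I(x)+\sum\big(\Omega(y)-H(x)\big)+O(|y-x|/s),\\
|\Omega(y)-H(x)|\les\eps\jb{\eps(x-X)}^{-5}\jb{y-x}^5,\qquad
|q^I(x)-H(x)|\les|x-X|/s+\eps\mathbf 1_{|x-X|\ge D}.
\end{gather*}
The increments of $F$ at the constant $q^I(x)$ are additive up to products of two of them.
Replacing the base point $q^I(x)$ by $H(x)$ costs the increment times $|q^I(x)-H(x)|$. By
locality,
\[|R_1|\les\frac1s+\eps^2\jb{\eps D}^{-2}\sum_a\jb{\eps d_a}^{-2},\qquad
\|R_1\|^2\les\frac N{s^2}+\eps^3\jb{\eps D}^{-4}.\]
The last term contributes $O(\eps^2)$ per crossing to $\int\|R_1\|^2ds$. Crossings are
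separated by times of order $N$, so the sum of $\eps^k$ over all crossings is
$O(\eps_0^{k-1})$ for $k>1$. This gives \eqref{A2}.
\end{proof}

We compare $q$ with $\bar q$ by relative entropy with weights and shifts, a method
developed by Kang and Vasseur \cite{KV}. Here we cannot afford to lose a constant factor
on each dyadic time interval, since there are about $\ln N$ of them. We therefore remove
the coupling between the two families by interaction functionals, which are relatives of
Varadhan's identity as used in \cite[Section 4]{GJO}.

\begin{proof}[Proof of Proposition \ref{P3}]
Let $v_j(\tau)=q_j(\tau)-\bar q(j-\xi(\tau),s(\tau))$. We evaluate $\rho_a,p_a,g$ at the
same points. Let $m_a=\sum\rho_av_a/\sum\rho_a$ and $\bar v=N^{-1}\sum v$. For a large
constant $K$, define the two shifts by
\[\dot\xi+c_a(\dot s-1)=Km_a\quad(a=1,2),\qquad\xi(0)=0,\quad s(0)=N/\eps_0 .\]
We assume that $\|v\|\le\delta_2$ and will improve this bound. The constant $\delta_2$ is
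small depending on $K$, and $o(1)$ now includes quantities which are small with it. Then
$\dot\xi=o(1)$ and $\dot s=1+o(1)$.

By locality, $q_j(0)=q^I(j)+O(N^{-1}+\eps_0\jb{d_1}^{-2})$. Hence
$\|v(0)\|\les\eps_0^{1/2}$ and, by conservation, $|\bar v|\les1/N$. We only use
$|\bar v|\les N^{-2/3}$. By \eqref{A1} and \eqref{A2},
\begin{equation}\label{veq}
\dot v=-\nabla\big(F(q)-F(\bar q)+R_1\big)-R_2+S,\qquad S_a=Km_ap_a+o(1)g|m|.
\end{equation}
Let $\cD=\|\nabla v\|^2+\sum g|v|^2$, so that $\eps|m|^2\les\cD$ and
$\sum g|v|\les(\eps\cD)^{1/2}$. We denote by $\cE$ any term bounded by
\[o(1)\cD+C_K\cD^{1/2}\big(\|R_1\|+\eps^{1/2}|\bar v|\big)+C\|v\|\|R_2\|.\]
By locality, \eqref{veq} implies
\begin{equation}\label{transp}
\dot v_a+c_a\nabla v_a=\nabla J_a+S_a-R_{2,a},\qquad
\sum g|J|^2\le o(1)\cD+\|R_1\|^2 .
\end{equation}

\noindent{\it Step 1. Relative entropy.}
Write $G(q|\bar q)=G(q)-G(\bar q)-G'(\bar q)v$. For constants $\alpha_a$ let
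\[\cH_0=\sum_a\sum(1+\alpha_a\bar q_b)\,\eta_a(q|\bar q)=(\tfrac12+o(1))\|v\|^2 .\]
For an entropy $\eta$ with flux $\zeta$, let $h=\eta'(q)-\eta'(\bar q)$ and
$\Phi=\zeta(q)-\zeta(\bar q)-\eta'(\bar q)(f(q)-f(\bar q))$. Then
$\frac d{d\tau}\eta(q|\bar q)=h\cdot\dot v+\eta'(q|\bar q)\cdot\dot{\bar q}$. For
functions of a continuous variable,
\[h\cdot\partial_x(f(q)-f(\bar q))=\partial_x\Phi+\eta''(\bar q)\bar q_x\cdot f(q|\bar q)
-\eta'(q|\bar q)\cdot f'(\bar q)\bar q_x .\]
On the lattice this holds with a Taylor remainder which vanishes to second order both in
$(\nabla v,\nabla\bar q)$ and in $(v,\nabla v)$. Moreover
$F_j(q)-f(q_j)=\sum_iB_{ji}(q)\nabla q_i$ with rapidly decaying coefficients, and in this
term we sum by parts. These two contributions add up to a quadratic form in $\nabla v$ with
constant coefficients, and an error bounded by
$o(1)\|\nabla v\|^2+C\|gv\|\|\nabla v\|+C\|gv\|^2=o(1)\cD$. The quadratic form is the one
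for the linearized equation at $0$, namely $-\langle\Lambda v,v\rangle$.

By \eqref{A1}, $\dot{\bar q}+f'(\bar q)\nabla\bar q=o(1)g$. For $\eta_a$ we have
$\Phi=c_av_a^2/2+o(1)|v|^2$, so the derivatives of its weight contribute
$\frac12\alpha_a(c_a-c_b)\sum p_bv_a^2+\cE$. The term $S$ contributes
$K\sum_am_a\sum p_av_a+\cE=-K\eps|m|^2+\cE$. The remaining main term is
$-\frac12\sum_a\sum p_af_a''(0)(v,v)$. In view of \eqref{fpp}, we can choose $\alpha_a$ so
that the total coefficient of $\sum p_bv_a^2$ is $\frac14$. We find
\begin{equation}\label{H0}
\dot\cH_0=-\langle\Lambda v,v\rangle
+\sum_a\sum\Big(\frac{\rho_a}2-\frac{\rho_b}4-\frac1{4s}\Big)v_a^2
-K\eps|m|^2+\sum(p_1+p_2)v_1v_2+\cE .
\end{equation}

\noindent{\it Step 2. Coercivity.}
Split $v$ at a fixed frequency below which the Hermitian part of $\Lambda$ exceeds
$\frac23\nu\theta^2$. The high part has $\sum\rho_a|v^{\rm high}|^2\les\eps^2\|\nabla v\|^2$.
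Applying \eqref{I1} to the low part, we get
\[\sum_a\sum\rho_av_a^2\le\tfrac32\langle\Lambda v,v\rangle+C\eps|m|^2+o(1)\cD .\]
Together with \eqref{symb} and \eqref{I3}, this turns \eqref{H0} into
\begin{equation}\label{coer}
\dot\cH_0\le-c_*\cD-\tfrac K2\eps|m|^2+\sum\Big(\frac2s-\rho_1-\rho_2\Big)v_1v_2+\cE
\end{equation}
for large $K$, with $c_*>0$ independent of $K$.

\medskip\noindent{\it Step 3. Interaction functionals.}
Let $\nabla^{-1}v_b$ be the periodic primitive of $v_b-\bar v_b$ with mean zero, and let
$W_b$ be the one with $\sum\rho_aW_b=0$. With $\tilde v_a=v_a-m_a$, define
\[\cI_0=\frac1s\sum v_1\nabla^{-1}v_2,\qquad\cI_a=\sum\rho_a\tilde v_aW_b .\]
We have $\|\nabla^{-1}v\|\le N\|v\|$. By \eqref{I2},
\begin{equation}\label{Wb}
\sum\rho_aW_b^2\les\eps^{-2}\sum g|v|^2 .
\end{equation}
So the three bilinear forms have norm $O(\eps)$ on $\ell^2$. In particular, $R_2$
contributes $\cE$ to their derivatives.

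We differentiate $\cI_0$ by means of \eqref{transp} and sum by parts. The transport terms
give $\frac{2c_0}s\sum v_1v_2$, up to $O(s^{-1}\|v\|\|\nabla v\|+\eps|\bar v|^2)$. The terms
with $J$ are $O(s^{-1}\|v\|\|J\|)$. Since $\sum|S|\les K\eps|m|$, those with $S$ are
$O(s^{-1}\sum|v|\sum|S|)=O(K\eps\cD)$. The derivative of $1/s$ gives $O(\eps\cD)$. Thus
\begin{equation}\label{I0}
\dot\cI_0=\frac{2c_0}s\sum v_1v_2+\cE .
\end{equation}
In $\dot\cI_a$ the derivatives of the two normalizing constants drop out, because
$\tilde v_a$ and $W_b$ have $\rho_a$-mean zero. We have $|\nabla\rho_a|\les\eps\rho_a$ and
$\dot\rho_a+c_a\nabla\rho_a=o(1)\eps\rho_a$. By \eqref{Wb}, the transport terms and the
term with $\dot\rho_a$ add up to $(c_a-c_b)\sum\rho_a\tilde v_av_b+o(1)\cD$. The terms with
$J$ are $O(\cD^{1/2}(\sum g|J|^2)^{1/2})$, again by \eqref{Wb}. Those with $S$ are at most
$\sum\rho_a|S||W_b|+C\sum\rho_a|\tilde v_a|\sum|S|\les K\eps\cD$. Thus
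\begin{equation}\label{Ia}
\dot\cI_a=2c_a\sum\rho_av_1v_2+O\big(|m|(\eps\cD)^{1/2}\big)+\cE,
\end{equation}
where the constant in $O(\cdot)$ does not depend on $K$.

\medskip\noindent{\it Step 4. Conclusion.}
Let
\[\cH=\cH_0-\frac{2\cI_0-\cI_1+\cI_2}{2c_0}=(\tfrac12+o(1))\|v\|^2 .\]
By \eqref{I0} and \eqref{Ia}, the products $v_1v_2$ in \eqref{coer} cancel. We fix $K$ so
large that the middle term of \eqref{Ia} is absorbed, and then fix $\delta_2$. We obtain
\[\dot\cH\les\|R_1\|^2+\eps|\bar v|^2+\|R_2\|\cH^{1/2}.\]
At a crossing, $\cH^{1/2}$ changes by at most a constant times the norm of the jump of
$\bar q$. Since $\int\eps|\bar v|^2ds\les N^{-1/3}\ln N$, \eqref{A2} gives
\[\|v\|\les\eps_0^{1/2}+N^{-1/6}\ln N .\]
For small $A$ and large $N$ this improves $\|v\|\le\delta_2$, up to $s=N^{5/3}$.

At that time $\|\bar q\|\les N^{-1/6}$, so $\|q\|$ is small. If $\eps_0\le N^{-2/3}$, this
is true from the start. The computation of Step 1 with $\bar q=0$ gives
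$\frac d{d\tau}\sum(\eta_1+\eta_2)(q)\le-c\|\nabla q\|^2$. Hence $q$ stays small and tends
to its mean. We have shown that $\sup_{\tau,j}|w_j|=o(1)$. In particular $[w]\le\delta/2$,
and the solution is admissible.

A perturbation of size $N^{-2/3}$ at some time changes $\|v\|$ and $\|q\|$ by
$O(N^{-1/6})$ and keeps $|\bar v|\les N^{-2/3}$. The same estimates therefore apply
after it.
\end{proof}

\appendix
\section{Local maps and weighted inequalities}
\subsection{Local maps}
Let $\varrho(y)=(1+|y-y_0|/r)^{-p}$. On $\ell^\infty(\Z)$, or on a H\"older space on $\R$,
let $\|\cdot\|_\varrho$ be the supremum of $\varrho$ times the local norms. A $C^{10}$ map
between such spaces is local if it commutes with the shift by one cell and, for $r=1$, every
$p\ge0$ and $1\le k\le10$,
\[\|F^{(k)}(w)(h_1,\dots,h_k)\|_\varrho\le C_p\|h_1\|_\varrho\prod_{i>1}\|h_i\|\]
uniformly in $w$ and $y_0$. For sequences this means
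$|\partial_{i_1}\cdots\partial_{i_k}F_j|\le C_p\jb{\max_l|i_l-j|}^{-p}$ for all $p$.

For fixed $p$ and $r\to\infty$, the weighted norm of a local linear operator is
asymptotically at most a fixed multiple of its unweighted norm. To see this, split the
argument at a large distance from the point of evaluation. On the near part $\varrho$ is
almost constant, and on the far part we use the bound with $p+1$. Hence contraction
estimates, and growth rates of semigroups (up to an arbitrarily small loss), carry over to
the weighted norms when $r\ge r(p)$. In particular, compositions of local maps and inverses
of local maps close to the identity are local. Gronwall's lemma gives, for two solutions of
\eqref{lat},
\begin{equation}\label{prop}
|w_j(\tau)-\tilde w_j(\tau)|\le C_pe^{C_0\tau}\sup_i\jb{i-j}^{-p}|w_i(0)-\tilde w_i(0)|,
\end{equation}
with $C_0$ independent of $p$.

\subsection{Weighted inequalities}
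\begin{lemma}
Let $N^{-2/3}\le\eps\ll1$, let $\rho$ be the $N$-periodization of $\rho^\eps(\cdot-X)$, and
let $d$ be the distance to $X+N\Z$. If $v$ is an $N$-periodic sequence with $\rho$-mean
$m$, then
\begin{align}
\sum\rho(v-m)^2&\le(\nu+o(1))\|\nabla v\|^2,\label{I1}\\
\sum\rho(v-m)^2&\les\eps^{-2}\sum\rho|\nabla v|^2,\label{I2}\\
\sum\eps^2\jb{\eps d}^{-4}v^2&\les\|\nabla v\|^2+\sum\rho v^2.\label{I3}
\end{align}
\end{lemma}
\begin{proof}
Expansion in Legendre polynomials gives
$\min_c\int_{-1}^1(h-c)^2\le\frac12\int_{-1}^1(1-y^2)h'^2$, as in \cite{KV}. With
$y=\tanh(\eps x/4\nu)$ this becomes $\min_c\int\rho^\eps(h-c)^2\le\nu\int h_x^2$. We apply
it to the linear interpolant of $v$ on $|x-X|\le N/2$, extended by constants. Passing from
integrals to sums, and adding the periodic copies of $\rho^\eps$, costs
$O(\eps+N^2e^{-c\eps N})\|\nabla v\|^2$. This proves \eqref{I1}. Since
$\rho\sim\eps^2e^{-\eps d/2\nu}$, \eqref{I2} follows by writing $v_j-v_{\lfloor X\rfloor}$
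as a sum of differences and using Young's convolution inequality. For \eqref{I3}, average
$v_j^2\le2v_i^2+2|i-j|\|\nabla v\|^2$ over $|i-X|\le1/\eps$ and sum against the weight.
\end{proof}

\end{document}
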